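\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\CP}{\mathbb{CP}^2}

\begin{document}

\title[$A_n$ singularities and torus knots]{On $A_n$ Singularities of Symplectic Curves and Cobordisms Between Torus Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every $d$, the largest $n$ for which a symplectic plane curve of degree $d$ has a singular point of type $A_n$. It equals $\frac12(d-1)(d-2)+\lfloor d^2/4\rfloor$. We also compute the smooth cobordism distance between any two-stranded torus knot and the torus knot $T(p,q)$, $p<q$, with an error smaller than $3p/4$, and with no error if $q\equiv\pm1\pmod p$. Both results come from a construction that converts the crossings of a torus braid into twists on its pinch bands. The matching obstructions come from the upsilon invariant, whose value on torus knots was expressed through pinch moves by Jabuka and Van Cott.
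\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A singular point of a plane curve has {\em type $A_n$} if it is locally given by $y^2=x^{n+1}$. Its link is the torus link $T(2,n+1)$. An old problem asks how large $n$ can be for a curve of degree $d$ in $\CP$. The answer is at most $(\frac34+o(1))d^2$, see \cite{GN}. Orevkov \cite{Orevkov} constructed algebraic curves with $n=(\frac7{12}+o(1))d^2$, and pseudoholomorphic curves with $n=(\frac23+o(1))d^2$. These are the best constructions known to us. In this work we solve the pseudoholomorphic problem in every degree. We use the following form of it.

\begin{definition}
A {\em symplectic curve} is a closed subset of $\CP$ which is a smooth symplectic surface away from finitely many points, and which near each of these points is a reduced complex curve for some complex structure tamed by the Fubini--Study form. Its {\em degree} is its class in $H_2(\CP)=\mathbb Z$.
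\end{definition}

The problem has a counterpart for knots. The {\em cobordism distance} $d_c(K,K')$ is the least genus of a smooth, connected, oriented cobordism between $K$ and $K'$ in $S^3\times[0,1]$. The invariants $\tau$ and $\upsilon=\Upsilon(1)$ of \cite{OS,OSS} change by at most the genus along such a cobordism. The knot $T(2,2h+1)$ has $\tau=h$ and $\upsilon=-h$. Therefore, if $g=\frac12(p-1)(q-1)$ and $\upsilon=\upsilon(T(p,q))$, then
\begin{equation}\label{LowerBound}
d_c\big(T(2,2h+1),T(p,q)\big)\ \ge\ \max\{\,|g-h|,\ |\upsilon+h|\,\}.
\end{equation}
Feller \cite{Feller} proved that \eqref{LowerBound} is an equality when $T(p,q)$ has braid index 3 or 4. Baader, Feller, Lewark and Zentner \cite{BFLZ} did the same for braid index 6. For large braid index, Orevkov's construction, in the form given in \cite{Feller}, leaves a gap of quadratic size between the two sides.

\begin{question}\label{Question}
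How far is \eqref{LowerBound} from being an equality for a general torus knot?
\end{question}

The number $\upsilon$ has a geometric meaning. Draw $T(p,q)$ on the standard torus, and call a short band between two adjacent strands a {\em pinch band}. Nonorientable surgery on it, called a {\em pinch move}, gives a smaller torus knot \cite{Batson}. Let $\vartheta=\vartheta(p,q)$ be the number of pinch moves after which an unknot first appears, and write that unknot as $T(p_0,1)$ with $p_0\ge0$. Jabuka and Van Cott \cite[Theorem 1.13]{JVC} proved that
\begin{equation}\label{PinchFormula}
\upsilon(T(p,q))=\tfrac12\vartheta+\tfrac14(p_0-pq).
\end{equation}
They computed the nonorientable 4-genus of many torus knots by comparing the surface built from pinch bands with the lower bound that $\upsilon$ provides.

\subsection{Twisting in place of pinching}
We make a similar comparison for orientable surfaces. We select $\lfloor p/2\rfloor$ disjoint pinch bands in a $p$-stranded torus braid, and we insert half twists at them instead of performing pinch moves. It turns out that one saddle move converts a crossing between two pairs of strands into three such half twists. This rate is exactly the largest that $\upsilon$ permits.

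\begin{theorem}\label{MainCurves}
Let $d\ge2$ and $n\ge1$. There is a symplectic curve of degree $d$ in $\CP$ with a singular point of type $A_n$ if and only if
$$n\le \tfrac12(d-1)(d-2)+\lfloor d^2/4\rfloor.$$
If this holds, the curve can be chosen to have no other singular point.
\end{theorem}

In particular, the asymptotic constant in the pseudoholomorphic problem is $\frac34$. The new part of Theorem \ref{MainCurves} is the existence of the curves. The upper bound follows quickly from an inequality of Zemke \cite{Zemke}, and for even $d$ it agrees with the classical signature bound.

Our second result answers Question \ref{Question} up to an error that depends only on the braid index.

\begin{theorem}\label{MainDistance}
Let $2\le p<q$ be relatively prime, and let $g$ and $\upsilon$ be the genus and the upsilon invariant of $T(p,q)$. There is an integer $e=e(p,q)$, with $0\le e<\frac34p$, such that for every $h\ge0$
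$$d_c\big(T(2,2h+1),T(p,q)\big)\ \le\ \max\{\,|g-h|,\ |\upsilon+h|\,\}+e.$$
Moreover:
\begin{itemize}
\item[(a)] If $2h\le g-\upsilon-e$, then the distance equals $g-h$.
\item[(b)] If $p$ is even, then $e=\frac14\big(p-2\vartheta(p,q)\big)$.
\item[(c)] If $q\equiv\pm1\pmod p$, then $e=0$.
\end{itemize}
\end{theorem}

Part (b) has a direct interpretation. The construction twists $p/2$ pinch bands, while $\vartheta$ pinch moves suffice to unknot $T(p,q)$. The error is half the difference between these numbers.

\begin{corollary}\label{MainCorollary}
If $2\le p<q$ and $q\equiv\pm1\pmod p$, then \eqref{LowerBound} is an equality for every $h\ge0$.
\end{corollary}

Every torus knot of braid index $3$, $4$ or $6$ satisfies the hypothesis. Thus the corollary contains the distance formulas of \cite{Feller} and \cite{BFLZ}, and extends them to infinitely many knots of every braid index.

\begin{example}
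For $d=2,\dots,10$ the largest $n$ in Theorem \ref{MainCurves} is
$$1,\ 3,\ 7,\ 12,\ 19,\ 27,\ 37,\ 48,\ 61.$$
The knot $T(8,9)$ has $g=28$ and $\upsilon=-16$. Its closest two-stranded torus knot is therefore $T(2,45)$, at distance $6$.
\end{example}

The method of building cobordisms by deleting letters from positive braid words is taken from \cite{Baader,Feller,BFLZ}. The construction was also suggested by Persson's curves of degree $2k$ with $3k$ singular points of type $A_{k-1}$ \cite{Persson}. Their total Milnor number is asymptotic to $\frac34d^2$, but it is spread over many points. Symplectic curves with one singular point of type $A_{2h}$ were studied for small $h$ by Etnyre and Golla \cite{EG}, in the language of symplectic hats.

\subsection{Organization}
Section \ref{SectionWords} collects the facts about braids that we need. Section \ref{SectionTwisting} contains the construction, in Proposition \ref{PropositionReduction}, and applies it to full twists and to torus knots. Section \ref{SectionDefect} compares the outcome with $\upsilon$. Theorems \ref{MainCurves} and \ref{MainDistance} are proved in Section \ref{SectionProofs}, and Section \ref{SectionRemaining} describes what is left open.

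\section{Relationships among positive braid words}\label{SectionWords}

Let $\sigma_1,\dots,\sigma_{p-1}$ be the Artin generators of the braid group $B_p$, and regard $B_{p-1}$ as a subgroup of $B_p$ in the usual way. Put
$$\delta_p=\sigma_1\sigma_2\cdots\sigma_{p-1}.$$
The closure of $\delta_p^q$ is $T(p,q)$, and the full twist $\Delta_p^2=\delta_p^p$ is central in $B_p$. We write $|\alpha|$ for the length of a positive word $\alpha$.

\begin{definition}
For positive words $\alpha,\beta$ in $B_p$, write $\alpha\succeq\beta$ if $\beta$ is obtained from $\alpha$ by finitely many steps of two kinds: deleting a letter, and replacing a positive word by another positive word that represents a conjugate braid.
\end{definition}

\begin{lemma}\label{LemmaConsequences}
Suppose that $\alpha\succeq\sigma_1^N$ in $B_p$, with $N\ge1$.
\begin{itemize}
\item[(a)] The braid $\alpha$ is conjugate to the product of $\sigma_1^N$ and some conjugates of $\sigma_1$.
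\item[(b)] Suppose that $|\alpha|=(p-1)q$ and that the closure of $\alpha$ is the knot $T(p,q)$, of genus $g$. Then there is a connected oriented cobordism $F$ from $T(p,q)$ to $T(2,N)$ with $-\chi(F)=2g-(N-1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from the identity $u\sigma_iv=uv\cdot v^{-1}\sigma_iv$, since all generators are conjugate to $\sigma_1$.

For (b), deleting a letter changes the closure by an oriented saddle move. Conjugate positive words have equal length, so there are $|\alpha|-N$ saddles. The closure of $\sigma_1^N$ is the split union of $T(2,N)$ and $p-2$ unknots, which we cap off with disks. This gives
$$-\chi(F)=(p-1)q-N-(p-2)=2g-(N-1).$$
Every component of $F$ meets the knot $T(p,q)$, so $F$ is connected.
\end{proof}

The following identities are standard, and we include their short proofs.

\begin{lemma}\label{LemmaIdentities}
For $p\ge2$ we have
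\begin{align}
\sigma_{i+1}\delta_p&=\delta_p\sigma_i &&(1\le i\le p-2),\label{Shift}\\
\delta_p^2\sigma_{p-1}&=\sigma_1\delta_p^2,\label{Wrap}\\
\delta_p^r&=\delta_{p-1}^r\,\sigma_{p-1}\sigma_{p-2}\cdots\sigma_{p-r}&&(1\le r\le p-1),\label{LastStrand}\\
(\delta_p\sigma_{p-1})^{p-1}&=\Delta_p^2.\label{Root}
\end{align}
\end{lemma}

\begin{proof}
Equation \eqref{Shift} is immediate from the braid relations. It gives $\sigma_{p-1}=\delta_p^{p-2}\sigma_1\delta_p^{-(p-2)}$, and \eqref{Wrap} follows because $\delta_p^p$ is central.

Equation \eqref{LastStrand} is clear for $r=1$. To pass from $r$ to $r+1$, multiply on the right by $\delta_p$, move this factor to the left past $\sigma_{p-1}\cdots\sigma_{p-r}$ using \eqref{Shift}, and write it as $\delta_{p-1}\sigma_{p-1}$.

A similar induction gives $(\delta_p\sigma_{p-1})^j=\delta_p^j\,\sigma_{p-j}\cdots\sigma_{p-1}$ for $1\le j\le p-1$. The case $j=p-1$ is \eqref{Root}.
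\end{proof}

\section{Twisting the pinch bands}\label{SectionTwisting}

Throughout this section $k\ge1$ is fixed, $p$ equals $2k$ or $2k+1$, and we abbreviate $\delta=\delta_{2k}$.

\subsection{Band words}
Group the first $2k$ strands into the pairs $(2i-1,2i)$. A letter $\sigma_{2i-1}$ is then a half twist at the pinch band that joins the $i$-th pair. We call these $k$ letters {\em odd}, and the remaining letters {\em even}. A {\em twist word} is a positive word in the odd letters. The odd letters commute with one another, and we put $O=\sigma_1\sigma_3\cdots\sigma_{2k-1}$.

A {\em block} is one of the words
\begin{align*}
X_i&=\sigma_{2i}\,\sigma_{2i-1}\sigma_{2i+1}\,\sigma_{2i}\qquad(1\le i\le k-1),\\
J&=\sigma_{2k}\,\sigma_{2k-1}^2\,\sigma_{2k}\qquad\qquad(\text{only if }p=2k+1).
\end{align*}
In $X_i$ one pair of strands crosses the next pair, and in $J$ the unpaired strand travels once around the last pair. Every block has the form $\sigma_{2i}\,u\,\sigma_{2i}$, where $u$ is a twist word of length two.

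The braid relations give
$$X_i\sigma_{2i-1}=\sigma_{2i+1}X_i\qquad\text{and}\qquad X_i\sigma_{2i+1}=\sigma_{2i-1}X_i.$$
They also show that $X_i$ commutes with all other odd letters, and that $J$ commutes with every odd letter. Hence a twist word can be moved past a block, and it remains a twist word of the same length.

\begin{definition}
A {\em band word} is a formal product $V$ of odd letters and blocks. Its {\em weight} $w(V)$ counts $1$ for each factor that is an odd letter, and $3$ for each factor that is a block.
\end{definition}

\begin{lemma}\label{LemmaBandWords}
We have
$$\delta^2=\sigma_1^2X_1X_2\cdots X_{k-1}\qquad\text{and}\qquad\Delta_{2k+1}^2=(\delta^2J)^k.$$
Thus $\delta^2$ and $\Delta^2_{2k+1}$ are represented by band words of weights $3k-1$ and $3k^2+2k$, respectively.
\end{lemma}

\begin{proof}
For $k\ge2$, two applications of \eqref{LastStrand} with $r=2$ give
$$\delta_{2k}^2=\delta_{2k-2}^2\,\sigma_{2k-2}\sigma_{2k-3}\,\sigma_{2k-1}\sigma_{2k-2}=\delta_{2k-2}^2X_{k-1}.$$
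Since $\delta_2^2=\sigma_1^2$, the first formula follows.

For the second, write $x=\sigma_{2k-1}$ and $z=\sigma_{2k}$. Then
$$z^2xz^2=z(xzx)z=(xzx)xz=xJ.$$
Since $\delta=\delta_{2k-1}x$ and $z$ commutes with $\delta_{2k-1}$, we obtain
$$(\delta_{2k+1}z)^2=\delta z^2\,\delta_{2k-1}xz^2=\delta\,\delta_{2k-1}\,z^2xz^2=\delta^2J.$$
Now apply \eqref{Root} with $p=2k+1$.
\end{proof}

From here on, $\delta^2$ and $\Delta_{2k+1}^2$ stand for these band words.

\subsection{The reduction to two strands}
The next proposition is the heart of the paper. In it, a single factor $\delta_p$ turns even letters into odd ones, and is not itself used up until the last step.

\begin{proposition}\label{PropositionReduction}
Let $V=t\,\delta^2\,W$, where $t$ is a twist word and $W$ is a band word. Then in $B_p$
$$V\delta_p\ \succeq\ \sigma_1^{\,w(V)+1}.$$
\end{proposition}

\begin{proof}
We induct on the number of blocks in $W$. By moving odd letters to the left and absorbing them into $t$, we may assume that $W$ is a product of blocks. This does not change $w(V)$.

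Suppose that $W$ is not empty, and write $W=W'\cdot\sigma_{2i}u\sigma_{2i}$, where the second factor is the last block. Delete the first letter of this block and apply \eqref{Shift}:
$$t\,\delta^2W'\sigma_{2i}u\sigma_{2i}\,\delta_p\ \succeq\ t\,\delta^2W'u\,\sigma_{2i}\delta_p\ =\ t\,\delta^2W'u\,\delta_p\,\sigma_{2i-1}.$$
The last word is conjugate to $V'\delta_p$, where $V'=(\sigma_{2i-1}t)\,\delta^2\,(W'u)$. In passing from $V$ to $V'$ we have exchanged one block for three odd letters. Hence $w(V')=w(V)$, and the induction hypothesis applies to $V'$.

Now suppose that $W$ is empty, so that $w(V)+1=|t|+3k$. Deleting all even letters of $\delta_p$ leaves $t\,\delta^2O$, which is conjugate to $(Ot)\,\delta^2$.

We next collect all twists on one band. By \eqref{Shift} and \eqref{Wrap}, conjugation by $\delta^2$ permutes the $k$ odd letters cyclically. If $s$ is an odd letter and $u$ is a twist word, then $su\delta^2$ is conjugate to $u\delta^2s=s'u\delta^2$, where $s'$ is the next odd letter in the cycle. So each letter of $Ot$ can be changed into $\sigma_1$, and $(Ot)\,\delta^2$ is conjugate to $\sigma_1^{|t|+k}\delta^2$.

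Finally, let $j\ge3$. By \eqref{LastStrand} we have $\delta_j^2=\delta_{j-1}^2\sigma_{j-1}\sigma_{j-2}$. Deleting $\sigma_{j-1}$ leaves $\delta_{j-1}^2\sigma_{j-2}$, which equals $\sigma_1\delta_{j-1}^2$ by \eqref{Wrap}. Doing this for $j=2k,2k-1,\dots,3$ gives
$$\sigma_1^{|t|+k}\delta^2\ \succeq\ \sigma_1^{|t|+k+(2k-2)}\delta_2^2=\sigma_1^{|t|+3k},$$
as required.
\end{proof}

\subsection{Full twists and torus knots}

\begin{proposition}\label{PropositionFullTwist}
For $d\ge2$ let $n(d)=\frac12(d-1)(d-2)+\lfloor d^2/4\rfloor$. Then $\Delta_d^2\succeq\sigma_1^{n(d)+1}$ in $B_d$.
\end{proposition}

\begin{proof}
Note that $n(2k)=3k^2-3k+1$ and $n(2k+1)=3k^2$. For $d=2$ and $d=3$ we have $\Delta_2^2=\sigma_1^2$ and $\Delta_3^2=\sigma_1^2\,\sigma_2\sigma_1^2\sigma_2\succeq\sigma_1^4$. So let $k\ge2$.

If $d=2k$, delete the even letters from one factor $\delta$ to get
$$\Delta_d^2=\delta^{2k}\ \succeq\ (\delta^2)^{k-1}O\cdot\delta_d.$$
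The band word $(\delta^2)^{k-1}O$ has weight $(k-1)(3k-1)+k=n(d)$.

If $d=2k+1$, write the last factor of $\Delta_d^2=(\delta^2J)^k$ as
$$\delta^2J=\delta\cdot\delta_d\cdot\sigma_{2k-1}^2\sigma_{2k}.$$
Delete its final letter and the even letters of its first $\delta$, and move $\sigma_{2k-1}^2$ to the front of the whole word by conjugation. This gives
$$\Delta_d^2\ \succeq\ \sigma_{2k-1}^2(\delta^2J)^{k-1}O\cdot\delta_d.$$
The band word in front of $\delta_d$ has weight $2+(k-1)(3k+2)+k=n(d)$.

In both cases Proposition \ref{PropositionReduction} completes the proof.
\end{proof}

Let $2\le p<q$ be relatively prime. We define an integer $\mu(p,q)$ as follows. If $p=2k$ and $q=2m+1$, set
\begin{equation}\label{MuEven}
\mu(p,q)=(3k-1)m.
\end{equation}
If $p=2k+1$, write $q=pm+r$ with $m\ge1$ and $1\le r\le2k$, and set
\begin{equation}\label{MuOdd}
\mu(p,q)=(3k^2+2k)m+\begin{cases}
\frac32k(r-1)&\text{if $r$ is odd},\\[1mm]
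\frac32kr-2k+1&\text{if $r$ is even and }r<2k,\\[1mm]
3k^2-k&\text{if }r=2k.
\end{cases}
\end{equation}

\begin{proposition}\label{PropositionTorusKnots}
The knot $T(p,q)$ is the closure of a positive word $\alpha$ in $B_p$ of length $(p-1)q$ with $\alpha\succeq\sigma_1^{\mu(p,q)+1}$.
\end{proposition}

\begin{proof}
If $p=2k$, take $\alpha=\delta_p^q=(\delta^2)^m\delta_p$ and apply Proposition \ref{PropositionReduction}.

Let $p=2k+1$. By \eqref{LastStrand}, and since $\delta\sigma_{2k}=\delta_p$,
\begin{equation}\label{OddWord}
\delta_p^q=(\Delta_p^2)^m\,\delta^{r-1}\cdot\delta_p\cdot\sigma_{2k-1}\sigma_{2k-2}\cdots\sigma_{2k+1-r}.
\end{equation}
The last product has $r-1$ letters, of which $\lfloor r/2\rfloor$ are odd.

Suppose that $r<2k$, and take $\alpha=\delta_p^q$. Delete the even letters of that last product, and move the odd ones to the front by conjugation, where they form a twist word $t$. If $r$ is even, also delete the even letters from one factor of $\delta^{r-1}$. We arrive at $V\delta_p$, with
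$$V=t\,(\Delta_p^2)^m(\delta^2)^{(r-1)/2}\qquad\text{or}\qquad V=t\,(\Delta_p^2)^m(\delta^2)^{(r-2)/2}\,O,$$
according as $r$ is odd or even. By Lemma \ref{LemmaBandWords}, the number $w(V)-(3k^2+2k)m$ equals, respectively,
$$\tfrac{r-1}2+(3k-1)\tfrac{r-1}2\qquad\text{or}\qquad\tfrac r2+(3k-1)\tfrac{r-2}2+k.$$
In both cases $w(V)=\mu(p,q)$. Since $m\ge1$, Proposition \ref{PropositionReduction} applies.

If $r=2k$, then \eqref{OddWord} reads $\delta_p^q=(\Delta_p^2)^m\,\Delta_{2k}^2\,\sigma_{2k}\cdots\sigma_1$. Reading a braid word backwards preserves full twists and reverses the orientation of the closure, and torus knots are reversible. Hence $T(p,q)$ is also the closure of $\delta_p\,\Delta_{2k}^2(\Delta_p^2)^m$, and so of
$$\alpha=(\Delta_p^2)^m(\delta^2)^k\cdot\delta_p.$$
The band word in front of $\delta_p$ has weight $(3k^2+2k)m+k(3k-1)=\mu(p,q)$, and Proposition \ref{PropositionReduction} applies again.
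\end{proof}

\section{Comparing the construction with $\upsilon$}\label{SectionDefect}

For relatively prime $p,q\ge1$ put
$$G(p,q)=\tfrac12(p-1)(q-1)-\upsilon(T(p,q)).$$
For $2\le p<q$ we define the integer in Theorem \ref{MainDistance} to be
$$e(p,q)=G(p,q)-\mu(p,q).$$
Besides \eqref{PinchFormula}, we use the recursion of Feller and Krcatovich \cite{FK}, in the form stated in \cite[Lemma 3.1]{JVC}:
$$\upsilon(T(p,q+p))=\upsilon(T(p,q))-\lfloor p^2/4\rfloor.$$
It implies that
\begin{equation}\label{GRecursion}
G(p,q+p)-G(p,q)=\begin{cases}3k^2-k&\text{if }p=2k,\\3k^2+2k&\text{if }p=2k+1.\end{cases}
\end{equation}
Since $G$ is symmetric and $G(p,1)=0$, we get in particular
\begin{equation}\label{GValues}
G(2k+1,2k)=3k^2-k\qquad\text{and}\qquad G(2k,2k-1)=(3k-1)(k-1).
\end{equation}

\begin{proposition}\label{PropositionDefect}
Let $2\le p<q$ be relatively prime. Then $e(p,q)<\frac34p$. If $p$ is even, then $e(p,q)=\frac14(p-2\vartheta(p,q))$. If $q\equiv\pm1\pmod p$, then $e(p,q)=0$.
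\end{proposition}

\begin{proof}
First let $p=2k$ and $q=2m+1$. Pinch moves preserve the parities of the two parameters, and they preserve the inequality $p\le q$ \cite[Lemma 2.5]{JVC}. The final unknot is therefore $T(0,1)$, that is, $p_0=0$. Formula \eqref{PinchFormula} gives
$$G(p,q)=(2k-1)m+\tfrac12k(2m+1)-\tfrac12\vartheta=(3k-1)m+\tfrac12(k-\vartheta).$$
By \eqref{MuEven} we obtain $e(p,q)=\frac12(k-\vartheta)=\frac14(p-2\vartheta)$, which is less than $\frac34p$.

By \eqref{GRecursion}, the difference $G(2k,2m+1)-(3k-1)m$, defined for $m\ge0$, depends only on $2m+1$ modulo $2k$. It vanishes for $m=0$, and by \eqref{GValues} it vanishes for $m=k-1$. So $e(p,q)=0$ when $q\equiv\pm1\pmod p$.

Now let $p=2k+1$ and $q=pm+r$ as in \eqref{MuOdd}. By \eqref{GRecursion},
$$G(p,q)=(3k^2+2k)m+G(p,r).$$
If $r=1$ or $r=2k$, then $G(p,r)$ equals $0$ or $3k^2-k$, and $e(p,q)=0$. For the other values of $r$, formula \eqref{PinchFormula} gives $-\upsilon(T(p,r))\le\frac14pr$, and hence
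$$G(p,r)\le\tfrac32kr-k+\tfrac14r.$$
Comparing with \eqref{MuOdd}, we find that $e(p,q)\le\frac12k+\frac14r$ if $r$ is odd, and $e(p,q)\le k-1+\frac14r$ if $r$ is even. Since $r<2k$, both bounds are less than $\frac32k<\frac34p$.
\end{proof}

\section{The Main Proofs}\label{SectionProofs}

\subsection{Proof of Theorem \ref{MainCurves}}
We use two known results. The first realizes factorizations of the full twist by curves \cite{Moishezon,KK}.

\begin{theorem}[Moishezon; Kharlamov--Kulikov]\label{Realization}
Suppose that $\Delta_d^2\in B_d$ is a product of conjugates of $\sigma_1^{r_1},\dots,\sigma_1^{r_s}$, with all $r_i\ge1$. Then there is a symplectic curve of degree $d$ in $\CP$ with one singular point of type $A_{r_i-1}$ for each $r_i\ge2$, and with no other singular points.
\end{theorem}

The curve is a $d$-sheeted braided surface in the line bundle $\CP\setminus\{\mathrm{pt}\}\to\mathbb{CP}^1$, with local models $y^2=x^{r_i}$. It becomes symplectic when it is scaled toward the zero section.

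The second result is the case $t=1$ of Zemke's inequality for $\Upsilon(t)$ in negative definite 4-manifolds \cite[Theorem 1.1]{Zemke}, applied to $\overline{\CP}$.

\begin{theorem}[Zemke]\label{ZemkeBound}
Suppose that a knot $K\subset S^3$ bounds a smooth, connected, oriented surface of genus $\gamma$ in punctured $\overline{\CP}$, whose homology class is $d$ times a generator. Then
$$\upsilon(K)\ge-\lfloor d^2/4\rfloor-\gamma.$$
\end{theorem}

Suppose first that $1\le n\le n(d)$. By Proposition \ref{PropositionFullTwist}, and after deleting further letters, $\Delta_d^2\succeq\sigma_1^{n+1}$. Since $\Delta_d^2$ is central, Lemma \ref{LemmaConsequences}(a) writes it as the product of $\sigma_1^{n+1}$ and conjugates of $\sigma_1$. Theorem \ref{Realization} now gives a symplectic curve of degree $d$ whose only singular point has type $A_n$.

Conversely, let a symplectic curve of degree $d$ have a singular point $P$ of type $A_n$. Replace a neighborhood of each singular point by its Milnor fiber. The result is a smooth symplectic surface of degree $d$. It is connected, because two components would have positive degrees and would therefore intersect. By the adjunction formula its Euler characteristic is $3d-d^2$.

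Let $\Sigma$ be the part of this surface outside a small ball around $P$. The Milnor fiber at $P$ has Euler characteristic $1-n$, so
$$\chi(\Sigma)=3d-d^2-1+n.$$
After reversing the ambient orientation, $\Sigma$ is a surface of degree $d$ in punctured $\overline{\CP}$ with boundary $T(2,n+1)$, and it has no closed components. If $n$ is odd, attach a band in a collar of the boundary to change $T(2,n+1)$ into $T(2,n+2)$.

In either case we obtain a connected surface with boundary $T(2,2h+1)$, where $h=\lceil n/2\rceil$. Its genus is
$$\gamma=\begin{cases}\frac12(d-1)(d-2)-\frac12n&\text{if $n$ is even},\\[1mm] \frac12(d-1)(d-2)-\frac12(n-1)&\text{if $n$ is odd},\end{cases}$$
and thus $h-\gamma=n-\frac12(d-1)(d-2)$. Since $\upsilon(T(2,2h+1))=-h$, Theorem \ref{ZemkeBound} gives $h-\gamma\le\lfloor d^2/4\rfloor$. This says that $n\le n(d)$. \qed

\subsection{Proof of Theorem \ref{MainDistance} and Corollary \ref{MainCorollary}}
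Write $\mu=\mu(p,q)$ and $e=e(p,q)$, so that $\mu=g-\upsilon-e$. Let $\alpha$ be the word from Proposition \ref{PropositionTorusKnots}.

Suppose that $2h\le\mu$. Then $\alpha\succeq\sigma_1^{2h+1}$, and Lemma \ref{LemmaConsequences}(b) gives a cobordism of genus $g-h$ from $T(p,q)$ to $T(2,2h+1)$. By \eqref{LowerBound} the distance is exactly $g-h$. This proves (a), and the main inequality for such $h$ once we know that $e\ge0$.

Suppose that $2h\ge\mu$. Lemma \ref{LemmaConsequences}(b) gives a connected cobordism from $T(p,q)$ to $T(2,\mu+1)$ with $-\chi=2g-\mu$. Follow it by the $2h-\mu$ saddles that change the closure of $\sigma_1^{\mu+1}\in B_2$ into that of $\sigma_1^{2h+1}$. The result is a connected cobordism from $T(p,q)$ to $T(2,2h+1)$ of genus
$$\tfrac12\big((2g-\mu)+(2h-\mu)\big)=g+h-\mu=\upsilon+h+e.$$
Comparing this with \eqref{LowerBound} shows that $e\ge0$. It also proves the main inequality for these $h$.

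The bound $e<\frac34p$ and parts (b) and (c) are contained in Proposition \ref{PropositionDefect}. Corollary \ref{MainCorollary} follows from part (c) and \eqref{LowerBound}. \qed

\section{Remaining cases}\label{SectionRemaining}

Theorem \ref{MainCurves} is a complete answer for symplectic curves, but we do not know whether these curves are isotopic to algebraic ones. The algebraic problem remains open. The theorem does show that no obstruction valid for all symplectic curves can lower the constant $\frac34$.

We have also not decided whether \eqref{LowerBound} is an equality for every torus knot. The first cases not covered by Corollary \ref{MainCorollary} have braid index $5$. Here $G(5,2)=4$ and $G(5,3)=7$, so \eqref{MuOdd} gives $e(5,q)=1$ for $q\equiv\pm2\pmod5$. For instance, Theorem \ref{MainDistance} leaves the two possibilities
$$d_c\big(T(2,21),T(5,7)\big)\in\{2,3\}.$$
For even $p$, part (b) of that theorem locates the loss in twisting $p/2$ bands when $\vartheta$ is smaller than $p/2$. It would be interesting to find a version of Proposition \ref{PropositionReduction} that twists only the $\vartheta$ bands of the pinch sequence.

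\end{document}
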